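# Zariski Geometries in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete Zariski geometries of every dimension $n\ge4$ in which a family of curves joins and separates any two points, but no open set is an algebraic variety. This disproves a statement announced by Hrushovski and Zilber. We prove its birational form in dimensions two and three, and find the condition that must be added in general.

## 1. Introduction

Several theorems of geometry say that a space with enough curves on it is algebraic. A compact Kähler manifold, for example, is algebraic if any two of its points can be joined by a compact curve [Ca]. This paper asks how far such a conclusion follows from dimension theory alone.

The natural setting is a *Zariski geometry*: a set $X$ with Noetherian topologies on its powers, obeying the dimension laws of a smooth variety. Hrushovski and Zilber [HZ1, HZ2] proved that a very ample Zariski geometry of dimension one is an algebraic curve. In [HZ1, §1] they also state a version in higher dimensions, without proof, as an easy consequence. It says that if a family of curves on $X$ joins any two points and separates any two, then a dense open subset of $X$ is isomorphic to a variety. We show that this is false. The terms are defined in §2.

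**Theorem 1.** *Let $3\le a<n$. There is a complete, very ample Zariski geometry $X$ of dimension $n$ and algebraic dimension $a$. Any two points of $X$ lie on an irreducible curve of the very ample family, and another such curve separates them. No nonempty open subset of $X$ is homeomorphic to a variety, and $X$ is not birational to a variety.*

The set $X$ is a smooth complex projective variety, and the closed sets are certain subvarieties of its powers, with their usual components and dimensions. In the smallest case $X$ is a $\mathbf P^1$-bundle over $\mathbf P^3$. Its geometry is algebraic over every curve tangent to the contact structure of $\mathbf P^3$, but not over $\mathbf P^3$ itself.

We also prove that both bounds, $n\ge4$ and $a\ge3$, are sharp, and give a corrected statement valid in all dimensions. These positive results use the one-dimensional theorem and do not supersede it. They are birational in nature. We do not classify the nonalgebraic geometries, and our examples are all in characteristic zero.

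## 2. Zariski geometries

The axioms in higher dimension are not written out in [HZ1], though they are meant to include compact complex manifolds. We use those of [Z, Chapter 3]. A *dimension* assigns a natural number to each nonempty closed set, so that points have dimension $0$, finite unions have the maximum dimension, and a proper closed subset of an irreducible set has smaller dimension. A constructible set is given the dimension of its closure. In Theorem 1 the dimension is Krull dimension, as in [HZ1].

**Definition 1.** A *Zariski geometry* is a set $X$ with a Noetherian topology and a dimension on each $X^m$, such that $X$ is irreducible and the following hold.

- **(Z0)** Diagonals are closed. A map $X^m\to X^l$ whose coordinates are projections or constants is continuous.
- **(Z1)** The projection of an irreducible locally closed set $S$ contains a nonempty open subset of its closure $S'$.
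- **(Z2)** The nonempty fibers of $S\to S'$ have dimension at least $\dim S-\dim S'$, with equality over a nonempty open subset of $S'$.
- **(Z3)** $X$ is presmooth, and every irreducible closed set has a nonempty presmooth open subset.
- **(Z4)** No irreducible closed set is a countable union of proper closed subsets.

Here $U$ is *presmooth* if, for irreducible closed subsets $S_1,S_2$ of any $W=U^k\times X^l$, each component of $S_1\cap S_2$ has dimension at least $\dim S_1+\dim S_2-\dim W$. The geometry is *complete* if projections are closed maps.

We regard $X$ as a structure with a predicate for each closed set. A *generic point* of an irreducible closed set is a point of it, in an elementary extension, lying in no proper closed subset. "Definable" allows quotients. We use two known results.

- **(F1)** $X$ has quantifier elimination, and the Morley rank of a definable subset of $X^m$ is at most its dimension [Z, Chapter 3].
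- **(F2)** An irreducible closed set of dimension one is strongly minimal. If it is not locally modular, it is nonorthogonal to a definable algebraically closed field $K$. This field is *pure*: the definable subsets of $K^N$ are the algebraically constructible ones [HZ2], [Z, Chapter 4].

A *family of curves* on $X$ is given by irreducible closed sets $E\subseteq X^m$ and $C\subseteq E\times X$ such that $\dim C=\dim E+1$ and the fiber $C(e)$ is strongly minimal for generic $e\in E$.

**Definition 2.** $X$ is *very ample* if it has dimension at least two and carries a family of curves such that:

1. two independent generic points of a generic member form a generic point of $X^2$;
2. for any two distinct points of $X$, some member contains exactly one of them.

A family is *rigid* if, for some $m\ge2$, $m$ independent generic points of a generic member form a generic point of $X^m$ and lie on only finitely many generic members. Members that differ by a finite set are counted once.

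We call $X$ *birational to a variety* if a dense open subset of $X$ is in definable bijection with a constructible subset of some $K^N$, where $K$ is a definable pure algebraically closed field. Such a bijection matches the constructible sets in all powers.

The *algebraic dimension* of $X$ is the largest $a$ such that a definable map takes a generic point of $X$ to a generic point of $K^a$, for a definable algebraically closed field $K$. Parameters from an elementary extension are allowed here.

**Theorem 2.** *A very ample Zariski geometry of dimension two or three is birational to a variety. In any dimension, a very ample Zariski geometry that is not birational to a variety has algebraic dimension at least three.*

**Theorem 3.** *A very ample Zariski geometry is birational to a variety if and only if it carries a rigid family of curves.*

The construction behind Theorem 1 combines an idea from model theory with one from complex geometry. The next two sections describe them.

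## 3. Canonical bases

The *canonical base property*, which originates in [PZ], says roughly that the members of a family through a generic point are parametrized by a set internal to the non-locally-modular minimal types. Moosa and Pillay [MP], Moosa [Mo] and Chatzidakis [Ch] developed from it model-theoretic forms of the algebraicity criteria of complex geometry.

Hrushovski, Palacín and Pillay [HPP] showed that the property can fail in finite Morley rank. Their example is a tangent bundle with a weakened structure, on which the derivations of the field act as automorphisms; see also [L]. We take this use of derivations from them. We add the quotient by a contact distribution, which produces the curves, and the topologies on a compactification.

We shall need the following standard facts about a theory $T$ of finite Morley rank [P, Chapters 1, 2, 4 and 7]. We write $\operatorname{rk}$ for Lascar rank, which is additive, and $\operatorname{Cb}$ for the canonical base of a strong type.

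- **(S1)** Over a $|T|^+$-saturated model $M$, every type is domination-equivalent to a product of minimal types over $M$. Nonorthogonal types over $M$ have dependent realizations.
- **(S2)** A stationary type over $A\supseteq M$ that is orthogonal to $M$ is orthogonal to every type over a set independent of $A$ over $M$.
- **(S3)** If $\operatorname{stp}(b/A)$ is nonorthogonal to a minimal type $q$, then some $w\in\operatorname{acl}(Ab)\setminus\operatorname{acl}(A)$ has $\operatorname{stp}(w/A)$ almost internal to $q$. If $q$ is over $A$, there is $k$ such that $w$ is algebraic over $A$, any $k$ independent realizations of $\operatorname{stp}(w/A)$, and the realizations of $q$.
- **(S4)** If $b$ is interalgebraic over $M$ with a tuple of realizations of locally modular minimal types, then $\operatorname{Cb}(b/B)\in\operatorname{acl}(Mb)$ for all $B\supseteq M$.

## 4. Complex manifolds

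For compact complex manifolds the announced statement is a form of Campana's theorem on algebraic connectedness [Ca]. By Theorem 1, it cannot be deduced from the proper mapping theorem and the dimension theorem alone.

The geometric ingredient of our example is the contact structure of $\mathbf P^3$, given by the symplectic form
$$\omega(v,v')=v_0v'_3-v_3v'_0+v_1v'_2-v_2v'_1 .$$
A curve $t\mapsto[v(t)]$ is *Legendrian* if $\omega(v,dv)=0$. Such curves are well known to be plentiful [B]. We need the following precise form.

**Proposition 1.** *There is an irreducible family $\mathcal L$, defined over $\mathbf Q$, of quadruples $v$ of binary forms of degree $7$ without common zero, such that:*

*(a) each $v$ satisfies $\omega(v,dv)=0$ and maps $\mathbf P^1$ birationally onto its image;*

*(b) for any $y,y'\in\mathbf P^3$, equal or not, some $v$ maps $0$ to $y$ and $1$ to $y'$;*

*(c) for any $y\ne y'$, some $v$ takes the value $y$ exactly once and omits $y'$.*

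*Proof.* Let $p=\sum p_it^i$ and $q=\sum q_it^i$ have degree at most $4$, with $p_4q_3\ne p_3q_4$. Let $u$ be a primitive of $q\dot p-p\dot q$. It has degree $7$. Take for $\mathcal L$ the homogenizations of the vectors $A\cdot(1,p,q,u)$, with $A\in\operatorname{Sp}_4$. They are Legendrian. Since $1,p,q,u$ are linearly independent and $7$ is prime, the maps are birational onto their images.

For (b), use $A$ to place both points in the chart $v_0\neq0$. Choose $p,q$ general with the required values at $0$ and $1$. Then $I=\int_0^1(1-2t)q\,dt\ne0$. Adding $\lambda t(1-t)$ to $p$ changes $u(1)-u(0)$ by $2\lambda I$, so $u(0)$ and $u(1)$ can also be prescribed.

For (c), some $v$ takes the value $y$ exactly once, by (a) and the transitivity of $\operatorname{Sp}_4$. The orbit of $y'$ under the stabilizer of $y$ has dimension at least two, so it is not contained in the image of $v$. Translate $v$ by a suitable element of the stabilizer. ∎

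## 5. Proof of Theorem 1

**1. The variety.** Put $r=n-a$ and $Y=\mathbf P^3\times\mathbf P^{a-3}$. Let $X$ be the set of tuples
$$\bigl(v,\ z,\ (s_1:s'_1),\dots,(s_r:s'_r)\bigr),\qquad v\in\mathbf C^4\setminus0,\quad z\in\mathbf P^{a-3},\quad (s_i:s_i')\in\mathbf P^1,$$
modulo the rescaling $v\mapsto\lambda v$, $s_i\mapsto\lambda^2s_i$. This is a smooth projective variety of dimension $n$, defined over $\mathbf Q$, and a $(\mathbf P^1)^r$-bundle over $Y$. We write $\pi$ for the projections $X^m\to Y^m$, and $X^\circ$ for the part of $X$ where all $s_i'\neq0$.

A tangent vector to $Y$ at $([v],z)$ is represented by a pair $(\dot v,\dot z)$. The number $\omega(v,\dot v)$ is unchanged when a multiple of $v$ is added to $\dot v$, and it rescales by $\lambda^2$. So an $r$-tuple $\xi$ of tangent vectors $(\dot v_i,\dot z_i)$ acts on the fiber of $\pi$ by
$$s_i\mapsto s_i+\omega(v,\dot v_i)\,s'_i .$$
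This is an algebraic action $x\mapsto\xi\cdot x$ of the vector bundle $(TY)^r$ on $X$ over $Y$. It is transitive on each fiber of $X^\circ$. In the same way $(TY^m)^r$ acts on $X^m$.

Let $S\subseteq X^m$ be an irreducible closed subvariety, and let $B=\pi S$. Call $S$ *admissible* if
$$(T_{\pi s}B)^r\cdot s\subseteq S$$
for all $s$ in a dense Zariski open subset of $S$. The *closed* sets of our geometry are the finite unions of admissible subvarieties. Two kinds of Zariski closed set are evidently closed: those contained in a fiber of $\pi$, and those of the form $\pi^{-1}B$.

**2. Derivations.** Let $V$ be a variety defined over $F\subseteq\mathbf C$, and let $\delta$ be a derivation of $\mathbf C$ over $F$. Applying $\delta$ to the coordinates of a point $y\in V$ gives a tangent vector $\delta y\in T_yV$. This operation commutes with morphisms defined over $F$. If $y$ is generic over $F$, every tangent vector arises in this way, since derivations of $F(y)$ into $\mathbf C$ extend to $\mathbf C$.

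For $\delta=(\delta_1,\dots,\delta_r)\in\operatorname{Der}(\mathbf C/F)^r$ put
$$g_\delta(x)=(\delta_1\pi x,\dots,\delta_r\pi x)\cdot x .$$
These maps form a group $G_F$ of permutations of $X$. It acts diagonally on $X^m$, commutes with $\pi$, and fixes the $F$-points.

**Lemma 1.** *Let $S\subseteq X^m$ be Zariski closed and defined over a countable algebraically closed field $F$. Then $S$ is closed if and only if it is $G_F$-invariant.*

*Proof.* Suppose $S$ is invariant. Let $s$ be generic over $F$ in a component $S_1$, and put $B=\pi S_1$. The orbit of $s$ is $(T_{\pi s}B)^r\cdot s$. This is an irreducible subset of $S$ through $s$, and $s$ lies on no other component. So it is contained in $S_1$. That condition on $s$ is constructible over $F$, so $S_1$ is admissible.

Conversely, let $S$ be admissible. The issue is invariance at special points. Take a resolution of singularities $\rho:\tilde S\to S$ over $F$, and consider the morphism
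$$\beta:(T\tilde S)^r\to X^m,\qquad \beta(\tilde s,\xi)=d(\pi\rho)(\xi)\cdot\rho(\tilde s).$$
Its source is a vector bundle over $\tilde S$, hence irreducible. By admissibility it maps a dense open set into $S$, so its whole image lies in $S$. Given any $s\in S$, choose $\tilde s$ above it. Then
$$g_\delta(s)=\beta(\tilde s,\delta_1\tilde s,\dots,\delta_r\tilde s)\in S.\qquad∎$$

**3. The axioms.** Finitely many closed sets can be defined over one field $F$. So Lemma 1 shows that the closed sets are stable under intersection, and they form a Noetherian topology on $X^m$. The diagonals are invariant, and the maps in (Z0) are $G_F$-equivariant once $F$ contains their constants. This gives (Z0). Projections are equivariant and $X$ is projective, so the geometry is complete.

By definition, the algebraic components of a closed set are closed. Thus irreducibility has its usual meaning, and (Z4) holds because $\mathbf C$ is uncountable.

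We use the algebraic dimension. It equals the Krull dimension, because an admissible $S$ of positive dimension has a closed subset of codimension one. Indeed, if $\pi S$ is a point, every subvariety of $S$ is closed. Otherwise take the preimage of a hyperplane section of $\pi S$.

Let $S\subseteq X^m\times X^l$ be closed and defined over $F$. The set $\{b:\dim S(b)\ge k\}$ is Zariski closed. An element $g\in G_F$ maps $S(b)$ onto $S(gb)$. It preserves each fiber of $X^l\to Y^l$ and acts on it by an algebraic automorphism. So $S(b)$ and $S(gb)$ have isomorphic fibers over each point of $Y^l$, and hence have the same dimension. By Lemma 1, $\{b:\dim S(b)\ge k\}$ is closed. Apply this to the closure and the boundary of a locally closed set. Then (Z1) and (Z2) follow from the corresponding facts about varieties.

A smooth irreducible locally closed set is presmooth, by the dimension theorem of algebraic geometry. For (Z3) it remains to place the singular locus of an admissible $S$ inside a proper closed subset of $S$. Let $B=\pi S$, and let $B^\circ\subseteq B$ be a dense smooth open set with trivial tangent bundle. By continuity, the sections of $(TB^\circ)^r$ act on $S\cap\pi^{-1}B^\circ$. They are algebraic automorphisms, so they preserve its singular locus. The orbits are irreducible, so each component of the singular locus that dominates $B$ is admissible. The other components lie in the preimage of a proper subvariety of $B$, which is closed. Thus $X$ is a complete Zariski geometry.

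**4. The curves.** Let $\Lambda$ be the family of maps $\gamma:\mathbf P^1\to X$ given by
$$\gamma(t)=\bigl(v(t),\ z(t),\ (s_i(t):s'_i(t))_i\bigr).$$
Here $v\in\mathcal L$, the forms $s_i,s_i'$ are coprime of degrees $16$ and $2$, and $z$ is a tuple of quadratic forms without common zero. We omit $z$ if $a=3$. The family $\Lambda$ is irreducible. Its members are birational onto their images, which have a common degree $D$ in a fixed projective embedding of $X$.

The values of $z$ and $(s_i:s'_i)$ can be prescribed at any two points of $\mathbf P^1$. By Proposition 1(b), any two points of $X$ lie on a curve of $\Lambda$. By (c), given $x\ne x'$, there is such a curve through $x$ and not through $x'$, whether or not their images in $\mathbf P^3$ coincide.

The essential point is that every $g_\delta$ permutes these curves. Let $v^{\delta_i}$ be obtained by applying $\delta_i$ to the coefficients of $v$. For $t\in\mathbf C^2\setminus 0$,
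$$\delta_i\bigl(v(t)\bigr)=v^{\delta_i}(t)+dv_t(\delta_it).$$
Since $v$ is Legendrian, the term involving $\delta_it$ disappears on pairing with $v(t)$:
$$\omega\bigl(v(t),\delta_i(v(t))\bigr)=\omega\bigl(v(t),v^{\delta_i}(t)\bigr).$$
The right side is a form $\sigma_i(t)$ of degree $14$. Hence $g_\delta\circ\gamma$ is the member of $\Lambda$ obtained by replacing $s_i$ with $s_i+\sigma_is'_i$.

Put $m=D^2+1$. Let $C\subseteq X^{m+1}$ be the Zariski closure of the set of tuples lying on a common curve of $\Lambda$. It is irreducible. By the last paragraph it contains the $G_{\overline{\mathbf Q}}$-orbit of its generic point over $\overline{\mathbf Q}$, so it is admissible. Let $E$ be its projection to $X^m$.

The entries of any tuple in $C$ lie on an effective $1$-cycle of degree $D$, because the Chow variety is complete. If such a cycle meets a curve $\Gamma$ of $\Lambda$ in more than $D^2$ points, it equals $\Gamma$, by Bézout's inequality. Therefore $C(e)=\Gamma$ whenever $e$ consists of $m$ distinct points of $\Gamma$.

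So $(E,C)$ is a family of curves containing every curve of $\Lambda$. Condition (1) of Definition 2 holds because $\Lambda\times(\mathbf P^1)^2\to X^2$ is onto, and (2) was checked above.

**5. Nonalgebraicity.** An admissible $S\subseteq X$ that dominates $Y$ and meets $X^\circ$ contains the general fiber of $X^\circ$, so it equals $X$. Hence every irreducible closed hypersurface meeting $X^\circ$ is a union of fibers of $\pi$.

If an open subset of $X$ were homeomorphic to a variety, a smaller one $U\subseteq X^\circ$ would be homeomorphic to an affine variety. Any two points of $U$ would then be separated by an irreducible hypersurface. This fails for two points in the same fiber.

Now pass to a large algebraically closed field $\Omega\supset\mathbf C$. The points of $X$ over $\Omega$ form an elementary extension of the geometry. By the proof of Lemma 1, the maps $g_\delta$ with $\delta\in\operatorname{Der}(\Omega/\mathbf C)^r$ are automorphisms of it. They fix pointwise the definable quotient $Y$, which carries its full algebraic structure.

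Each fiber of $\pi$ is in definable bijection with a product of lines of $Y$. So every nonalgebraic type is nonorthogonal to $Y$. A definable infinite field nonorthogonal to $Y$ is internal to $Y$ [Po, Chapter 2]. Thus any definable algebraically closed field $K$ is fixed pointwise by the $g_\delta$ for which $\delta$ vanishes on a suitable small field $F$.

These $g_\delta$ are transitive on the fiber of $X^\circ$ over a point of $Y$ generic over $F$. After enlarging $F$, any definable map from $X$ to $K^N$ therefore factors generically through $Y$. So $X$ is not birational to a variety, and its algebraic dimension is $\dim Y=a$. ∎

## 6. Proofs of Theorems 2 and 3

Let $X$ have dimension $n\ge2$, with a family of curves satisfying condition (1) of Definition 2. We work in a universal domain, with imaginaries. By (F1), each irreducible closed set has a unique generic type, and the generic points of $X^m$ are the independent tuples of generic points of $X$.

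**1. Elements of rank one.** Fix a $|T|^+$-saturated model $M\supseteq X$. In steps 1–4 we name its elements, so that closure, rank and independence are taken over $M$ unless we say otherwise. Let $P$ be the algebraic closure of the set of all elements of rank one.

**Lemma 2.** *Let $b$ be a finite tuple.*

*(a) If $b\in\operatorname{acl}(B\cup P)$ and $b$ is independent of $B$, then $b\in P$.*

*(b) If $b\in P$, then $b$ is interalgebraic with a tuple of elements of rank one.*

*(c) $b$ is independent of $P$ over $\operatorname{acl}(b)\cap P$.*

*Proof.* (a) Let $b\in\operatorname{acl}(B\bar u)$, with $B$ finite and $\bar u$ a tuple of elements of rank one. Choose a finite $A\subseteq M$ on which their joint type is based. Some $B'\subseteq M$ realizes the strong type of $B$ over $A$ alone. By independence, $B'$ and $B$ have the same type over $Ab$. So $b$ is algebraic over $B'$ and elements of rank at most one.

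(b) Let $b\in\operatorname{acl}(\bar u)$, and let $B\subseteq\bar u$ be a basis of $\bar u$ over $b$. Then $B$ is independent of $b$, and $b$ is interalgebraic with $\bar u$ over $B$. Move $B$ into $M$ as in (a).

(c) For $c\in P$, the canonical base $\operatorname{Cb}(c/b)$ is algebraic over $b$. It is also definable from conjugates of $c$, so it lies in $P$. ∎

Let $e$ be generic in $E$ and $x$ generic in $C(e)$. Choose finite tuples $y,d$ with
$$\operatorname{acl}(y)=\operatorname{acl}(x)\cap P,\qquad\operatorname{acl}(d)=\operatorname{acl}(e)\cap P,$$
and put $a=\operatorname{rk}(y)$. By (S1), $a\ge1$.

A second generic point $x'$ of $C(e)$, independent of $x$ over $e$, has the same type as $x$ over $\operatorname{acl}(e)$. By condition (1) it is independent of $x$. Therefore
$$\operatorname{acl}(x)\cap\operatorname{acl}(e)=\operatorname{acl}(\emptyset).\tag{$*$}$$
Since $\operatorname{rk}(x/e)=1$, it follows that $x$ is interalgebraic over $e$ with every nonalgebraic element of $\operatorname{acl}(x)$. In particular $x\in\operatorname{acl}(ey)$. Lemma 2(c) gives $\operatorname{rk}(y/d)=\operatorname{rk}(y/e)=1$.

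**2. Small algebraic dimension.** The idea is that the next layer of $X$ above $y$ becomes algebraic over each curve of the base. On a surface, a moving curve meets finitely many fixed ones in enough points to control it.

**Proposition 2.** *If $a\le2$, then $x\in P$.*

*Proof.* Suppose not. We first show that $\operatorname{stp}(x/y)$ is nonorthogonal to $M$.

It is nonorthogonal to some minimal type $q$. By (S3) there are $e_1,\dots,e_l$, jointly interalgebraic with $e$, such that each $\operatorname{stp}(e_i/e_{<i})$ is nonalgebraic and almost internal to a minimal type $q_i$. As $x\in\operatorname{acl}(ey)$, there are a set $B$ and a realization $c$ of $q|B$ with $c\in\operatorname{acl}(Be)$. For the least $i$ with $c\in\operatorname{acl}(Be_{\le i})$, the types $q$ and $q_i$ are nonorthogonal.

Hence automorphisms fixing $\operatorname{acl}(e)$ preserve the nonorthogonality class of $q$. One of them carries $(x,y)$ to an independent pair $(x',y')$. Both $\operatorname{stp}(x/y)$ and $\operatorname{stp}(x'/y')$ are nonorthogonal to $q$, and so to each other. By (S2), $\operatorname{stp}(x/y)$ is nonorthogonal to $M$.

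By (S1) and (S3) we now obtain $w\in\operatorname{acl}(x)\setminus P$ and an integer $k$, such that $w$ is algebraic over $P$ and any $k$ independent realizations of $\operatorname{stp}(w/y)$.

Let $f=(e^1,\dots,e^k)$ be a Morley sequence in $\operatorname{stp}(e/d)$, independent of $x$ over $d$. We claim that
$$w\in\operatorname{acl}(f\cup P).\tag{$**$}$$
Both $e$ and $e^i$ are independent of $y$ over $d$. So we can choose $w^i$ such that $(e^i,w^i)$ and $(e,w)$ have the same type over $\operatorname{acl}(dy)$. Then $w^i\in\operatorname{acl}(e^iy)$, and the $w^i$ are independent over $dy$. Each is independent of $d$ over $y$, by Lemma 2(c). Thus they are independent realizations of $\operatorname{stp}(w/y)$, which proves $(**)$.

Note also that $d\in\operatorname{acl}(f)$, that $f$ is independent of $x$ over $y$, and that $\operatorname{rk}(y/f)=1$. In particular
$$\operatorname{rk}(f/y)=\operatorname{rk}(f)+1-a.$$

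Put $m=\operatorname{rk}(e)$, and let $(x_i,y_i,w_i)$, $0\le i\le m$, be a Morley sequence in $\operatorname{stp}(x,y,w/e)$. Since $w_i\in\operatorname{acl}(ey_i)$, the $m+1$ elements $w_i$ have total rank at most $m$ over the $y_i$. One of them is therefore algebraic over the others and $P$. By symmetry, $w_0$ is.

For $i=1,\dots,m$ in turn, choose $f_i$ so that $(x_i,y_i,w_i,f_i)$ has the type of $(x,y,w,f)$, with $f_i$ independent over $y_i$ of all the elements chosen so far. By $(**)$,
$$w_0\in\operatorname{acl}(\{f_1,\dots,f_m\}\cup P).$$
We show that $(f_1,\dots,f_m)$ is independent of $x_0$. Lemma 2(a) then gives $w_0\in P$, a contradiction.

Let $Z=(e,x_0,f_1,\dots,f_{i-1})$. Then $\operatorname{rk}(y_i/Z)=1$, so
$$\operatorname{rk}(y_if_i/Z)=\operatorname{rk}(f)+2-a .$$
To see that $f_i$ is independent of $Z$, it suffices to show $\operatorname{rk}(y_i/ef_i)\le2-a$. For $a=1$ this is clear.

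Let $a=2$, and suppose $y_i\notin\operatorname{acl}(ef_i)$. The rank one types $\operatorname{stp}(y_i/e)$ and $\operatorname{stp}(y_i/f_i)$ then have a common nonforking extension. Its canonical base lies in $\operatorname{acl}(e)\cap\operatorname{acl}(f_i)$, which is contained in $\operatorname{acl}(y_i)$. By $(*)$ it lies in $\operatorname{acl}(\emptyset)$. So $y_i$ is independent of $e$ and has rank one, contrary to $a=2$. ∎

**3. Rigid families.**

**Proposition 3.** *If the family is rigid, then $x\in P$.*

*Proof.* Let $m$ be as in the definition of rigidity. The canonical base $\epsilon=\operatorname{Cb}(x/e)$ is algebraic over any $m$ independent realizations of $\operatorname{tp}(x/\epsilon)$. Also $x\in\operatorname{acl}(\epsilon y)$.

Let $k$ be the maximum of $\operatorname{rk}(x/B)$ over all small sets $B$ with $x\in\operatorname{acl}(B\cup P)$. Take independent copies $(x_i,B_i)$, $1\le i\le m$, of a pair attaining it, and put $B=\bigcup B_i$. The tuple $\bar x=(x_1,\dots,x_m)$ is generic in $X^m$. So it consists of independent generic points of a generic curve, whose canonical base we again call $\epsilon$. We have $\epsilon\in\operatorname{acl}(\bar x)\subseteq\operatorname{acl}(B\cup P)$.

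Let $\bar x'$ consist of $m$ further generic points of this curve, independent over $B\epsilon$. Each is generic in $X$ and lies in $\operatorname{acl}(B\cup P)$. By the choice of $k$,
$$\operatorname{rk}(\epsilon/B)+m=\operatorname{rk}(\bar x'/B)\le mk=\operatorname{rk}(\bar x/B)=\operatorname{rk}(\epsilon/B)+\operatorname{rk}(\bar x/B\epsilon).$$
Thus $x_1$ and $x_2$ remain generic on the curve over $B\epsilon$, and have the same strong type over $B$. Its canonical base lies in $\operatorname{acl}(B_1)\cap\operatorname{acl}(B_2)=\operatorname{acl}(\emptyset)$. Hence $x_1$ is independent of $B_1$, and Lemma 2(a) applies. ∎

**4. The field.** We have $a\ge2$. Otherwise Proposition 2 gives $\operatorname{rk}(x)=1$. Then $x$ is independent of $e$, so $C=E\times X$ and $n=1$.

By Lemma 2(b), $y$ is interalgebraic with a tuple of elements of rank one. By $(*)$, the type of each is nonorthogonal to $C(e)$. If $C(e)$ were locally modular, (S4) and $(*)$ would make $y$ independent of $e$, giving $a=1$. So $C(e)$ is not locally modular.

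If $e'$ is generic and independent of $e$, then $C(e)$ and $C(e')$ are nonorthogonal to the same minimal type over $M$. They are therefore in definable finite-to-finite correspondence, up to finite sets. This is witnessed by a formula in $(e,e')$. The type of $e'$ over $Xe$ is finitely satisfiable in the model $X$, so the formula holds of some $(e,e_0)$ with $e_0$ in $X$ and $\dim C(e_0)=1$.

Apply (F2) to an infinite component of $C(e_0)$. We obtain a pure algebraically closed field $K$, defined over $X$ and nonorthogonal to $C(e)$. By (S1), $y$ is interalgebraic with $a$ independent elements of $K$. A code in $K$ for the finite set of conjugates of this tuple over $x$ is definable from $x$, and has transcendence degree $a$. So the algebraic dimension of $X$ is at least $a$.

Finally, if $x\in P$, then $x$ is algebraic over $M\cup K$. Finite satisfiability in $X$ of the type of $M$ over $Xx$ shows that $x$ is algebraic over $X\cup K$.

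**5. Separation.** We now work over the model $X$.

**Proposition 4.** *Suppose $X$ is very ample and its generic point is algebraic over $X\cup K$. Then $X$ is birational to a variety.*

*Proof.* Let $(E,C)$ be a very ample family, and let $G$ be the group of automorphisms of the universal domain fixing $X\cup K$ pointwise. Since $K$ is stably embedded, tuples with the same type over $X\cup K$ are $G$-conjugate [CH, Appendix]. A generic $x$ has a finite orbit $O(x)\subseteq\operatorname{acl}(Xx)$. Let $N_x$ be its pointwise stabilizer. We shall prove that $O(x)=\{x\}$.

If $x,x'$ are independent generic points, then $N_xN_{x'}=G$. To see this, enumerate the orbits as $o,o'$ and let $\sigma\in G$. Suppose a formula with parameters in $K$ and $o'$ distinguished $o$ from $\sigma o$. Quantifying over the parameters in $K$ and using finite satisfiability, we could replace $o'$ by a tuple from $X$, which is absurd. So some element of $N_{x'}$ carries $o$ to $\sigma o$.

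Next let $(e,x)$ be generic in $C$. We claim that $O(x)\subseteq C(e)$. The canonical base $\epsilon=\operatorname{Cb}(x/Xe)$ is definable from finitely many generic points, so its $G$-orbit is finite. The pointwise stabilizer $G'$ of this orbit is normal and has finite index in $G$.

A Morley sequence $(x_j)$ on $C(e)$ is pairwise independent, by condition (1). Two of the groups $N_{x_j}G'$ coincide, and by the first step they equal $G$. By conjugacy $N_xG'=G$, so $G'$ is transitive on $O(x)$. Thus every $\tilde x\in O(x)$ realizes $\operatorname{tp}(x/X\epsilon)$. Being interalgebraic with $x$, it is not algebraic over $Xe$. By stationarity it lies on $C(e)$.

We extend this to every member $C(e')$ through $x$. Fix $\tilde x\in O(x)$, and let $S$ be the irreducible closed set with generic point $(x,\tilde x)$. It has dimension $n$. By (Z3), every component of
$$\{(b,\tilde b,c,b')\in S\times C:\ b=b'\}$$
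has dimension at least $\dim C$.

Take a component containing $(x,\tilde x,e',x)$, with generic point $(b,\tilde b,c,b)$. Then $(b,\tilde b)$ is generic in $S$, so $\tilde b\in O(b)$. As $\tilde b$ is algebraic over $b$, the dimension bound makes $(c,b)$ generic in $C$. By the claim, $(c,\tilde b)\in C$. Since $C$ is closed, $(e',\tilde x)\in C$.

The roles of $x$ and $\tilde x$ are symmetric, so no member separates them. Condition (2) is first order, and gives $\tilde x=x$.

Hence $x=\varphi(c)$ for a definable function $\varphi$ and some $c\in K^N$. By purity, the set $\varphi^{-1}(x)$ has a code in $K$, and this code is interdefinable with $x$. Compactness and (F1) give the required bijection on a dense open subset of $X$. ∎

**6. Conclusion.** Let $X$ be very ample. By steps 4 and 5, it is birational to a variety whenever $x\in P$. If it is not birational to a variety, Proposition 2 gives
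$$3\le a<\operatorname{rk}(x)\le n .$$
Since the algebraic dimension is at least $a$, this proves Theorem 2.

If $X$ carries a rigid family, then $x\in P$ by Proposition 3, so $X$ is birational to a variety.

Conversely, let $X$ be birational to a variety. Its generic point is interdefinable with that of a projective variety $V$, which we may assume spans $\mathbf P^N$. Put $k=\dim V\ge2$ and $m=N-k+2$. By Bertini's theorem, a generic linear space $L$ of dimension $m-1$ meets $V$ in an irreducible curve, and this curve spans $L$. So $m$ independent generic points of the curve determine $L$. Their transcendence degree is $m(k-1)+m=mk$, so they form a generic point of $V^m$.

Transport these points, and one further independent generic point of the curve, to $X$. Let $C\subseteq X^m\times X$ be the closed set with this tuple as generic point. Its generic fiber agrees with the curve up to a finite set. It has dimension one, being in finite correspondence with $K$ and hence with a generic curve of the very ample family. Thus $C$ is a rigid family, and Theorem 3 follows. ∎
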